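# Global Leray solutions to the axisymmetric Navier–Stokes–Maxwell equations in the energy space

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the incompressible Navier–Stokes–Maxwell equations in $\mathbb R^3$ have a global weak solution satisfying the energy inequality for every axisymmetric datum of finite energy. Swirl is allowed in all fields, and no condition is imposed on size, regularity, or the speed of light. The limit of a Galerkin scheme is first identified as an energy-variational solution. We then reduce its regularity weight to zero by confining the loss of compactness to a set of light rays of small capacity. The problem without symmetry remains open.

## 1 Introduction

A conducting fluid moving through a magnetic field carries a current. This current radiates electromagnetic waves and acts back on the fluid through the Lorentz force. We write $u$ for the velocity, $p$ for the pressure, $E$ and $B$ for the electric and magnetic fields, and $j$ for the current. In $(0,\infty)\times\mathbb R^3$, they satisfy

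$$
\begin{aligned}
\partial_tu+(u\cdot\nabla)u-\nu\Delta u+\nabla p&=j\times B, & \operatorname{div}u&=0,\\
\partial_tE-\operatorname{curl}B=-j,\qquad \partial_tB+\operatorname{curl}E&=0, & \operatorname{div}B&=0,\\
j&=\sigma\,\mathbb Q(E+u\times B),
\end{aligned}\tag{1.1}
$$

with $\nu,\sigma>0$. The operator $\mathbb Q$ is either the identity (the standard Ohm law) or the Leray projection $\mathbb P$ (the solenoidal Ohm law, see [3]). The speed of light $c$ has been set to one. The general case reduces to this one by multiplying time by $c$ and dividing $u,E,B,j$ by $c$.

The energy law of (1.1) suggests that weak solutions in the sense of Leray exist for all data in $L^2$. However, it bounds $j$ and $B$ only in $L^2$, and Maxwell's equations do not regularize. The product $j\times B$ therefore cannot be identified in a weak limit by the usual arguments. The existence of Leray solutions is posed as an open problem in [9, 1, 2], and again in the recent work [10].

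In the plane, Masmoudi [14] proved global well-posedness for $(E_0,B_0)\in H^s$ with $s>0$. Yu [16] reached the energy space for a compressible model in one dimension. In three dimensions, global solutions for small data were constructed in [11, 9]. Arsénio and Gallagher [1] allow any $u_0\in L^2$, but need $(E_0,B_0)$ to be small in $\dot H^s$ with $s\in[\frac12,\frac32)$. Kang, Lee, and Nguyen [12] treat large data after replacing $-\Delta$ by $(-\Delta)^{3/2}$.

The closest earlier result is due to Arsénio, Hassainia, and Houamed [2]. They obtain unique global solutions for a class of regular axisymmetric data whose velocity has no swirl, provided that $c$ exceeds a threshold depending on the data.

We solve the Leray existence problem for all axisymmetric data. To our knowledge, global existence at a fixed speed of light was not known even for smooth, compactly supported axisymmetric data.

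We phrase the passage to the limit in the energy-variational formulation that Lasarzik and Reiter [13] applied to the Ericksen–Leslie equations (see [7] for a general framework). They keep the limit of the energies as an additional unknown and add the tested momentum equation to the energy inequality. Their non-compact force is a product of a dissipated quantity and a quantity controlled by the energy. It can be absorbed by the dissipation at the price of the energy defect times the weight $\frac12\|\varphi\|_{L^\infty}^2$, where $\varphi$ is the test function. The Lorentz force has the same structure. Since the weight contains no derivative of $\varphi$, we are free to make $\varphi$ vanish on very thin sets.

The new step is to find a thin set that carries the defect. A wave of high frequency travelling along a ray $\gamma$ is amplified by a factor of order at most $\exp(C\int|u(t,\gamma(t))|\,dt)$. For axisymmetric $u$, the rays with a large exponent sweep out a set of small logarithmic capacity in the meridional half-plane. This estimate degenerates at the axis, where the rays focus. We therefore remove a cylinder of radius $\delta$ around the axis. The current inside it feeds only $O(\delta)$ of energy into the rays that matter. Outside it, all but a thin set of rays are amplified by at most $\exp(C(\log\frac1\delta)^{3/4})$. The product of these two quantities tends to zero.

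Several tools are classical. Modifying test functions near a thin concentration set is the concentration-cancellation method of DiPerna and Majda [6], see also [8]. We also use wave packets [5], the smoothing of a coefficient at a power of the frequency combined with Strichartz estimates [4], a normal form [15], and equilibrium measures from potential theory.

Section 2 contains the results, a reduction for the continuous system, and the auxiliary lemmata. Section 3 introduces the scheme and proves its convergence.

## 2 Preliminaries, main results, and continuous system

We write $\|\cdot\|$ for the norm of $L^2(\mathbb R^3)$, $\langle f,g\rangle=\int f\cdot\overline g$, and $L^pX=L^p(0,T;X)$. The solenoidal fields in $C_c^\infty((0,T)\times\mathbb R^3)$ form the space $\mathcal D_T$. The Fourier projection onto $\{|\xi|\le n\}$ is $S_n$.

Let $r(x)=(x_1^2+x_2^2)^{1/2}$ and $\underline x=(r(x),x_3)$. The map $x\mapsto\underline x$ is 1-Lipschitz. A vector field is *axisymmetric* if $v(\mathcal R_\vartheta x)=\mathcal R_\vartheta v(x)$ for all rotations $\mathcal R_\vartheta$ about the $x_3$-axis.

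Put $F=(E,B)$ and $J=(j,0)$. The symmetric matrix $(e,b)\mapsto(-\xi\times b,\xi\times e)$ has eigenvalues $0$ and $\pm|\xi|$. Let $\Pi_\pm(\xi)$ be the eigenprojections for $\pm|\xi|$, and let $F^\pm=\Pi_\pm(D)F$. These projections annihilate gradients, and Maxwell's equations give

$$
\partial_tF^\pm\pm i|D|F^\pm=-\Pi_\pm J,\qquad F^-=\overline{F^+},\qquad F^\perp:=F^++F^-=(\mathbb PE,B).\tag{2.1}
$$

For dyadic $\lambda$, let $P_\lambda$ be the dilates of a smooth real radial multiplier, supported in $\{\lambda/2\le|\xi|\le2\lambda\}$, with $\sum_\lambda P_\lambda^2=I$. Let $\tilde P_\lambda$ be similar multipliers on wider annuli with $\tilde P_\lambda P_\lambda=P_\lambda$. If $m(D)$ has kernel $k$, and either $m$ or $W$ is scalar, Young's inequality gives

$$
\|[m(D),W]f\|\le\big\||x|k\big\|_{L^1}\|\nabla W\|_{L^\infty}\|f\|.\tag{2.2}
$$

### 2.1 Main results

A *finite-energy datum* is a triple $(u_0,E_0,B_0)$ in $L^2(\mathbb R^3)$ with $\operatorname{div}u_0=\operatorname{div}B_0=0$ and $\mathbb QE_0=E_0$. The energy and the momentum residual are

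$$
\mathcal E=\tfrac12\big(\|u\|^2+\|E\|^2+\|B\|^2\big),
$$

$$
\mathcal L(\varphi)=\iint-u\cdot\partial_t\varphi+\nu\nabla u:\nabla\varphi+\big((u\cdot\nabla)u-j\times B\big)\cdot\varphi\,dx\,dt .
$$

**Definition 2.1 (Energy-variational solutions, after [13]).** We call $(u,E,B,\mathcal E^*)$ an energy-variational solution with weight $\mathcal K$ if the following hold.

1. We have $u\in C_w([0,\infty);L^2)$, $E,B\in C([0,\infty);L^2)$, and $\nabla u,j\in L^2((0,\infty)\times\mathbb R^3)$. The initial values are attained. All equations of (1.1) other than the momentum equation hold in distributions.
2. The function $\mathcal E^*$ is non-increasing, $\mathcal E^*\ge\mathcal E$, and $\mathcal E^*(0)=\mathcal E(0)$.
3. For all $T>0$ and $\varphi\in\mathcal D_T$,

$$
\mathcal G(T)+\mathcal L(\varphi)\le\int_0^T\mathcal K(\varphi)\,(\mathcal E^*-\mathcal E)\,dt,\tag{2.3}
$$

where $\mathcal G(T)=\mathcal E^*(T)-\mathcal E^*(0)+\int_0^T\nu\|\nabla u\|^2+\sigma^{-1}\|j\|^2\,dt$.

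**Definition 2.2 (Leray solutions).** A triple $(u,E,B)$ is a Leray solution if it satisfies condition 1 and, for every $T>0$, we have $\mathcal L=0$ on $\mathcal D_T$ and

$$
\mathcal E(T)+\int_0^T\nu\|\nabla u\|^2+\sigma^{-1}\|j\|^2\,dt\le\mathcal E(0).
$$

**Theorem 2.3.** *Let $\nu,\sigma>0$ and $\mathbb Q\in\{I,\mathbb P\}$. For every axisymmetric finite-energy datum, system (1.1) has a global axisymmetric Leray solution.*

Without symmetry we obtain only the following statement, which is a direct adaptation of [13].

**Proposition 2.4.** *Every finite-energy datum admits an energy-variational solution with $\mathcal K(\varphi)=\frac\sigma2\|\varphi\|_{L^\infty(\mathbb R^3)}^2$.*

*Remark (Scope).* We claim neither uniqueness nor energy equality. The proof of Theorem 2.3 removes the weight $\mathcal K$, but does not show that $\mathcal E^*=\mathcal E$.

### 2.2 Proofs for the continuous system

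**Lemma 2.5.** *Suppose that an axisymmetric energy-variational solution satisfies $\mathcal G(T)+\mathcal L(\varphi)\le0$ for all $T$ and all axisymmetric $\varphi\in\mathcal D_T$ that vanish near the axis. Then it is a Leray solution.*

*Proof.* The choice $\varphi=0$ gives the energy inequality. Replacing $\varphi$ by $s\varphi$ and letting $s\to\pm\infty$ gives $\mathcal L(\varphi)=0$ for the fields in the statement.

Now let $\varphi\in\mathcal D_T$ be any axisymmetric field, and put $\Psi=\int_0^rs\,\varphi_3(t,s,x_3)\,ds$. Then $\partial_3\Psi=-r\varphi_r$. Choose a smooth $k$ with $k=1$ on $(-\infty,1]$ and $k=0$ on $[2,\infty)$, and put $k_m(r)=k(m^{-1}\log\frac1r)$. The field

$$
\varphi^m=k_m\varphi+k_m'\,r^{-1}\Psi\,e_3
$$

is solenoidal and vanishes near the axis. For $l=1,2$ we have $|k_m^{(l)}|\le Cm^{-1}r^{-l}$, with support in $[e^{-2m},e^{-m}]$. Moreover, $|\Psi|+|\partial_t\Psi|\le Cr^2$ and $|\nabla(r^{-1}\Psi)|\le C$. Hence $\varphi^m\to\varphi$ and $\partial_t\varphi^m\to\partial_t\varphi$ boundedly and a.e. on a fixed compact set, and $\|\nabla(\varphi^m-\varphi)\|_{L^2L^2}^2\le C/m$. Since $(u\cdot\nabla)u$ and $j\times B$ are integrable, $\mathcal L(\varphi)=0$.

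Finally, $\mathcal L(\varphi)$ does not change when an arbitrary $\varphi\in\mathcal D_T$ is replaced by its rotational average. ∎

### 2.3 Auxiliary lemmata

Fix $T>0$ and a closed rectangle $\underline\Omega\subset(0,\infty)\times\mathbb R$. Put

$$
\Omega=\{x:\underline x\in\underline\Omega\},\qquad r_0=\min_\Omega r,\qquad R=\max_\Omega|x|+T+2 .
$$

Constants $C,c$ may depend on $T,\Omega,\nu,\sigma,\mathcal E(0)$, and a fixed test function. They do not depend on the parameters $n,\lambda,\lambda_0,\delta$ below. Constants $C_\delta$ may also depend on $\delta$.

**Lemma 2.6 (Dispersion away from the axis).** *For axisymmetric $f\in L^2$, $\lambda\ge1$, and $\delta>0$,*

$$
\|P_\lambda^2e^{\pm it|D|}f\|_{L^2L^\infty(\{r\ge\delta\})}\le C_\delta\lambda^{3/4}\|f\| .
$$

*Proof.* Put $\tau=|t|+\lambda^{-1}$. The kernel of $P_\lambda^4e^{it|D|}$ satisfies the standard stationary phase bound

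$$
|k_t(x)|\le C\lambda^2\tau^{-1}\big(1+\lambda\big||x|-|t|\big|\big)^{-2}.
$$

Let $r(x),r(y)\ge\delta$. As a function of $\vartheta$, the quantity $|x-\mathcal R_\vartheta y|^2$ is a constant minus $2r(x)r(y)\cos(\vartheta-\vartheta_0)$. The angles with $\big||x-\mathcal R_\vartheta y|-|t|\big|\le s$ therefore have measure at most $C\delta^{-1}(s(|t|+s))^{1/2}$. Summing over $s=2^l/\lambda$ with $l\ge0$ gives

$$
\int_0^{2\pi}|k_t(x-\mathcal R_\vartheta y)|\,d\vartheta\le C\delta^{-1}\lambda^{3/2}|t|^{-1/2}.
$$

We argue by duality with $g\in L^2L^1$ supported in $\{r\ge\delta\}$. By averaging, we may assume that $g$ is axisymmetric. Then $|g|$ is invariant under rotations, and so

$$
\Big\|\int_0^TP_\lambda^2e^{\mp it|D|}g\,dt\Big\|^2\le C_\delta\lambda^{3/2}\iint\frac{\|g(t)\|_{L^1}\|g(s)\|_{L^1}}{|t-s|^{1/2}}\,ds\,dt\le C_\delta\lambda^{3/2}\|g\|_{L^2L^1}^2.\qquad∎
$$

A *cutoff* is a Lipschitz function $\chi:[0,T]\times\underline\Omega\to[0,1]$ that is smooth in $\underline x$. We also regard it as a function on $[0,T]\times\Omega$. With planar derivatives and norms over $\underline\Omega$, define

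$$
[\chi]=\|\chi\|_{L^\infty L^1}+\|\nabla_{t,\underline x}\chi\|_{L^2L^2}+\|\Delta_{\underline x}\chi\|_{L^2L^1}.
$$

**Lemma 2.7 (Solenoidal correction).** *Let $\varphi\in\mathcal D_T$ be axisymmetric and supported in the interior of $\Omega$, and let $[\chi]\le1$. There is a solenoidal field $w$, compactly supported in $(0,T)\times\mathbb R^3$, with*

$$
\|w-\chi\varphi\|_{L^2L^\infty}+\|\nabla_{t,x}w\|_{L^2L^2}\le C[\chi]^{1/2},\qquad\|w\|_{L^\infty H^2}\le C\|\chi\|_{L^\infty C^2}.
$$

*Proof.* We work in the plane of $z=\underline x$. The field $f=r\chi\,(\varphi_r,\varphi_3)$ satisfies

$$
\|f\|_{L^\infty L^1}+\|\Delta f\|_{L^2L^1}+\|f\|_{H^1((0,T)\times\mathbb R^2)}\le C[\chi]^{1/2}.
$$

Let $\Gamma=\frac1{8\pi}|z|^2(\log|z|-1)$, so that $\Delta\Gamma=\frac1{2\pi}\log|z|$. Put $\psi=2\operatorname{curl}(\Delta\Gamma*f)$. Since $\nabla^\perp\operatorname{curl}=\Delta-\nabla\operatorname{div}$,

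$$
\nabla^\perp\psi-f=(I\Delta\Gamma-2\nabla^2\Gamma)*\Delta f=\frac1{4\pi}\Big(I-2\frac{z\otimes z}{|z|^2}\Big)*\Delta f .
$$

The last kernel is bounded, so $\|\nabla^\perp\psi-f\|_{L^\infty}\le C\|\Delta f\|_{L^1}$.

Fix $\theta\in C_c^\infty((0,\infty)\times\mathbb R)$ with $\theta=1$ near $\underline\Omega$. Let $w$ have meridional components $r^{-1}\nabla^\perp(\theta\psi)$ and the same angular component as $\chi\varphi$. This field is solenoidal in $\mathbb R^3$. On $\operatorname{supp}\nabla\theta$, the function $\psi$ and each of its spatial derivatives are bounded by $C\|f\|_{L^1}$. The linear map $f\mapsto\nabla^\perp\psi$ is bounded on every $H^k$ and commutes with $\partial_t$. The estimates follow. ∎

**Lemma 2.8 (Pairs of rays).** *Let $\gamma,\gamma':[0,T]\to\{|x|\le R\}$ be affine, with $\max r(\gamma)\ge r_0/2$. Put $D=|\underline\gamma-\underline\gamma'|$ and $d=\max D$. For $0<s\le R$, $0<h\le2$, and $m\in\{0,1,2\}$,*

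$$
\int_{\{t:\,r(\gamma(t))\le s\}}\log^m\Big(2+\frac s{D(t)+h}\Big)dt\le Cs\,\log^m\frac{10R}{d+h}.
$$

*Proof.* By the Remez inequality, a polynomial $Q\ne0$ of degree at most two satisfies

$$
\big|\{t\in[0,T]:|Q(t)|\le\varepsilon\max\nolimits_{[0,T]}|Q|\}\big|\le C\sqrt\varepsilon .\tag{2.4}
$$

The choice $Q=r(\gamma)^2$ gives the case $m=0$. This also settles the case $d\le h$.

Let $d>h$. Consider the polynomials $r(\gamma)^2-r(\gamma')^2$ and $(\gamma_3-\gamma_3')^2$. Both are bounded in modulus by $D(2r(\gamma)+D)$, and one of them has maximal modulus at least $d^2/2$. By (2.4),

$$
\big|\{r(\gamma)\le s,\ D\le e^{-\tau}d^2s\}\big|\le Cse^{-\tau/2}\qquad\text{for }\tau\ge0 .
$$

Thus $(\log^+(d^2s/D))^m$ has integral at most $Cs$ over $\{r(\gamma)\le s\}$. We conclude with

$$
\log(2+s/D)\le\log(2+d^{-2})+\log^+(d^2s/D).\qquad∎
$$

### 2.4 Beams

For dyadic $\lambda\ge1$, put

$$
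\rho=\rho_\lambda=\lambda^{-1/200},\qquad\ell=\ell_\lambda=\lambda^{-7/8}.
$$

Let $\Theta_\lambda\subset\mathbb S^2$ be maximal among the $\rho^2$-separated sets invariant under $\omega\mapsto-\omega$. For $\omega\in\Theta_\lambda$, choose real smooth functions $c_\omega$ on $\mathbb S^2$, supported within distance $2\rho^2$ of $\omega$, such that

$$
\sum_\omega c_\omega^2=1,\qquad c_{-\omega}(\xi)=c_\omega(-\xi),\qquad|\nabla^lc_\omega|\le C_l\rho^{-2l}.
$$

Define the self-adjoint operators $m_{\lambda\omega}=c_\omega(D/|D|)P_\lambda$ and $M_{\lambda\omega}=\Pi_+m_{\lambda\omega}$. They satisfy

$$
\sum_\omega M_{\lambda\omega}^2=\Pi_+P_\lambda^2,\qquad\sum_{\lambda,\omega}\|M_{\lambda\omega}f\|^2\le\|f\|^2.\tag{2.5}
$$

For a symbol $m$, the constant in (2.2) is at most $C\lambda^{-1}\|m(\lambda\,\cdot)\|_{H^3}$. It is therefore bounded by

- $C\rho^{-6}\lambda^{-1}$ for $m_{\lambda\omega}$ and $M_{\lambda\omega}$,
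- $C\lambda^{-1}$ for $P_\lambda$ and $\Pi_+\tilde P_\lambda$,
- $C$ for $|D|\tilde P_\lambda$.

Choose $0\le\eta\in C_c^\infty(\{|x|<1\})$ whose integer translates sum to one. A *beam* is a triple $a=(\lambda,\omega,y)$ with $\omega\in\Theta_\lambda$ and $y\in\rho\mathbb Z^3$. We attach to it

$$
\gamma_a(t)=y+t\omega,\qquad\mathcal B_a(t)=\{x:|x-\gamma_a(t)|\le\rho\},\qquad\eta_a(t,x)=\eta\Big(\frac{x-\gamma_a(t)}\rho\Big),
$$

and write $\rho_a=\rho_\lambda$, $\ell_a=\ell_\lambda$. Finally, $G_s$ denotes a standard nonnegative radial mollifier supported in $\{|x|\le s\}$.

## 3 Approximate system

We truncate the fluid equation and keep Maxwell's equations and Ohm's law exact.

**Scheme 3.1.** Find $u_n=S_n\mathbb Pu_n$ and $F_n=(E_n,B_n)$, with initial values $S_n(u_0,E_0,B_0)$, such that

$$
\begin{gathered}
\partial_tu_n-\nu\Delta u_n=S_n\mathbb P\big(j_n\times B_n-(u_n\cdot\nabla)u_n\big),\\
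\partial_tE_n-\operatorname{curl}B_n=-j_n,\qquad\partial_tB_n+\operatorname{curl}E_n=0,\qquad j_n=\sigma\mathbb Q(E_n+u_n\times B_n).
\end{gathered}\tag{3.1}
$$

### 3.1 A priori estimates

**Proposition 3.2.** *The scheme has a unique global solution, which is axisymmetric if the datum is. Its energy $\mathcal E_n$ satisfies*

$$
\mathcal E_n(t)+\int_0^t\nu\|\nabla u_n\|^2+\sigma^{-1}\|j_n\|^2\,ds=\mathcal E_n(0).\tag{3.2}
$$

*Moreover,*

$$
\|\partial_tu_n\|_{L^2H^{-2}}\le C,\qquad\|(I-S_{n^2})F_n\|_{L^\infty L^2}\to0 .\tag{3.3}
$$

*Proof.* The Maxwell operator is skew-adjoint. All other terms are locally Lipschitz on $S_n\mathbb PL^2\times\mathbb QL^2\times\mathbb PL^2$, because $S_n$ maps $L^1$ into $L^2$ and $L^2$ into every $H^k$. Hence there is a unique local mild solution. It satisfies (3.2), since $(j\times B)\cdot u=-j\cdot(u\times B)$, and is therefore global. Uniqueness preserves the symmetry.

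Both nonlinear terms in the fluid equation are bounded in $L^2L^1\subset L^2H^{-2}$. This gives the first part of (3.3).

For the second part, regard $u_n$ as given and expand $F_n$ by iterating Duhamel's formula. Bernstein's inequality gives $\|u_n\|_{L^1L^\infty}\le C\sqrt n$. The term of order $l$ thus has norm at most $C(C\sqrt n)^l/l!$, and its spectrum lies in $\{|\xi|\le(l+1)n\}$. The sum of these norms over $l\ge n$ tends to zero. ∎

### 3.2 Converging subsequences

By the theorems of Arzelà–Ascoli, Aubin–Lions, and Helly, a subsequence satisfies, for every $T$,

$$
\begin{aligned}
(u_n,F_n)&\to(u,F)&&\text{in }C_w([0,T];L^2),\\
u_n&\to u&&\text{in }L^2L^2_{\rm loc},\\
(\nabla u_n,j_n)&\rightharpoonup(\nabla u,j)&&\text{in }L^2L^2,\\
\mathcal E_n(t)&\to\mathcal E^*(t)&&\text{for all }t .
\end{aligned}
$$

In particular, $u_n\times B_n\rightharpoonup u\times B$ in $L^2L^{3/2}$, so Ohm's law passes to the limit. So do Maxwell's equations, and Duhamel's formula gives $F\in C([0,\infty);L^2)$. Conditions 1 and 2 of Definition 2.1 follow. Passing to the limit in (3.2) and in the fluid equation, we find for $\varphi\in\mathcal D_T$

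$$
\mathcal G(T)+\frac1\sigma\limsup_n\|j_n-j\|_{L^2L^2}^2\le0,\qquad\mathcal L(\varphi)=\lim_n\iint X_n\cdot\varphi,\tag{3.4}
$$

where $X_n=(j_n-j)\times(B_n-B)$.

### 3.3 Energy of weakly amplified beams

In Sections 3.3 and 3.4 the datum is axisymmetric. Until Proposition 3.5, we omit the index $n$ on the solution.

Fix $0<\delta<\frac18\min\{r_0,1\}$ and a dyadic $\lambda_0$ with $\rho_{\lambda_0}\le\delta^2$. A beam is *relevant* if $\lambda_0\le\lambda\le2n^2$ and $\mathcal B_a(t)$ meets $\Omega$ for some $t\in[0,T]$. A relevant beam stays in $\{|x|\le R\}$ and satisfies $\max r(\gamma_a)\ge r_0/2$. There are at most $C\rho^{-7}$ relevant beams of frequency $\lambda$.

Define

$$
\phi_{\lambda\omega}=M_{\lambda\omega}F,\qquad e_a(t)=\int\eta_a|\phi_{\lambda\omega}|^2dx,\qquad e_a^*=\max_{[0,T]}e_a,
$$

$$
\alpha_a(t)=\mathbf 1_{\{r(\gamma_a(t))\ge\delta/2\}}\max_{\mathcal B_a(t)}G_\ell*|u(t)|,\qquad\kappa=\big(\log\tfrac1\delta\big)^{3/4}.
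$$

A relevant beam is *good* if $\int_0^T\alpha_a\,dt\le\kappa$, and *bad* otherwise.

**Proposition 3.3.** *With $F_0=(E_0,B_0)$,*

$$
\sum_{a\ \rm good}e_a^*\le Ce^{C\kappa}\Big(\delta+\|(I-S_{\lambda_0/2})F_0\|^2+C_\delta\lambda_0^{-1/800}\Big).
$$

*Proof.* We abbreviate $\phi=\phi_{\lambda\omega}$, $M=M_{\lambda\omega}$, and $m=m_{\lambda\omega}$. Two functions of time are related by $\simeq$ if the integral of their difference over each $[0,t]\subset[0,T]$ has modulus at most $C_\delta\rho^{-6}\lambda^{-1/8}$. Summed over the relevant beams of frequency $\lambda$, such errors are at most $C_\delta\rho^{12}$.

*Step 1: Transport.* The field $\phi=(e,b)$ solves Maxwell's equations with source $-MJ$. With $\Sigma=2\operatorname{Re}(e\times\overline b)$, it follows that

$$
\partial_t|\phi|^2+\operatorname{div}\Sigma=-2\operatorname{Re}(MJ\cdot\overline\phi).
$$

On the range of $\Pi_+(\omega)$ we have $e=-\omega\times b$ and $\omega\cdot b=0$, hence $\Sigma=\omega|\phi|^2$. Since $\|\phi-\Pi_+(\omega)\phi\|\le C\rho^2\|\phi\|$, we obtain $\|\Sigma-\omega|\phi|^2\|_{L^1}\le C\rho^2\|\phi\|^2$. As $\sum_y|\nabla\eta_a|\le C/\rho$, this gives

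$$
\dot e_a=\tau_a-2\operatorname{Re}\langle MJ,\eta_a\phi\rangle,\qquad\sum_{\omega,y}|\tau_a|\le C\rho .\tag{3.5}
$$

Put $\iota_a^2=\int\eta_a|MJ|^2$. By (2.5), the sum of $\iota_a^2$ over all beams is at most $\|j\|^2$. From $|\dot e_a|\le|\tau_a|+2\iota_ae_a^{1/2}$ we infer, for each $\lambda$,

$$
\sum_{\omega,y}e_a^*\le C .\tag{3.6}
$$

From now on, $a$ is relevant.

*Step 2: The axis.* Choose a rotation-invariant $\zeta\in C_c^\infty(\{r>\delta,\ |x|<R+1\})$ with $0\le\zeta\le1$ and $\zeta=1$ on $\{r\ge2\delta,\ |x|\le R\}$. Define the matrix field $V$ by

$$
V(e,b)=\sigma\zeta\,(e+u\times b,\,0).
$$

For either Ohm law, $j=\sigma(\mathbb PE+u\times B)+\nabla q$, where $\nabla q$ is bounded in $L^2(L^2+L^{3/2})$. Thus

$$
J=(1-\zeta)J+VF^\perp+(\zeta\nabla q,0).
$$

Normalize $q$ to have mean zero on $\{|x|<R+1\}$. Then $q\nabla\zeta$ is bounded by $C_\delta$ in $L^2W^{1,3/2}\subset L^2H^{1/2}$. Hence $M(\zeta\nabla q,0)=-M(q\nabla\zeta,0)$ has norm at most $C_\delta\lambda^{-1/2}$ in $L^2L^2$. Applying (2.2) to $[M,\zeta]$, we get

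$$
\langle MJ,\eta_a\phi\rangle\simeq\langle(1-\zeta)MJ,\eta_a\phi\rangle+\langle M(VF^\perp),\eta_a\phi\rangle .
$$

The first term on the right is bounded by $s_ae_a^{1/2}$, where $s_a=\mathbf 1_{\{r(\gamma_a)\le3\delta\}}\iota_a$. By Lemma 2.8, the set $\{r(\gamma_a)\le3\delta\}$ has measure at most $C\delta$. Summing over all frequencies gives

$$
\sum_{a\ \rm relevant}\|s_a\|_{L^1(0,T)}^2\le C\delta\|j\|_{L^2L^2}^2\le C\delta .\tag{3.7}
$$

*Step 3: Smoothing the coefficient.* Put $V_s=G_s*V$ and $g=(1+|u|+|\nabla u|)\mathbf 1_{\operatorname{supp}\zeta}$. Then $|\nabla V|\le C_\delta g$, $\|g\|_{L^2L^2}\le C$, and $g$ is invariant under rotations. Let $N_s(x)$ be the $L^2$-norm of $g(t)$ over the ring $\{z:|\underline z-\underline x|\le s\}$.

A ball of radius $s\le\delta^2$ meets each rotation orbit in $\operatorname{supp}\zeta$ in an arc of angle at most $Cs/\delta$. Hence $\int_{|z-x|\le s}g^2\le C_\delta sN_s(x)^2$, and so

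$$
|\nabla V_s(x)|+|\partial_sV_s(x)|\le Cs^{-3}\int_{|z-x|\le s}|\nabla V|\le C_\delta s^{-1}N_s(x).\tag{3.8}
$$

In particular, for dyadic $\mu\ge\lambda_0$,

$$
\|\nabla V_{\ell_\mu}\|_{L^2L^\infty}\le C_\delta\mu^{7/8}.
$$

We also have $\|V-V_{\ell_\mu}\|_{L^2L^2}\le C_\delta\mu^{-7/8}$, and $V_{\ell_\mu}$ vanishes on $\{r<\delta/2\}$. Lemma 2.6 and Duhamel's formula for (2.1) give, for all dyadic $\mu\ge1$,

$$
\|P_\mu^2F^\perp\|_{L^2L^\infty(\{r\ge\delta/2\})}\le C_\delta\mu^{3/4}.
$$

Write $F^\perp=F^{\le}+\sum_{\mu\ge4\lambda}P_\mu^2F^\perp$. By summation, and Bernstein's inequality for frequencies below one, $F^\le$ is bounded by $C_\delta\lambda^{3/4}$ in the same norm. Since $mP_\mu=0$ for $\mu\ge4\lambda$,

$$
\begin{aligned}
m(VP_\mu^2F^\perp)&=m\big((V-V_{\ell_\mu})P_\mu^2F^\perp\big)+m[V_{\ell_\mu},P_\mu]P_\mu F^\perp,\\
m(VF^\le)&=V_\ell\,mF^\perp+m\big((V-V_\ell)F^\le\big)+[m,V_\ell]F^\le .
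\end{aligned}
$$

In $L^1L^2$, the first line is bounded by $C_\delta\mu^{-1/8}$. The last two terms of the second line are bounded by $C_\delta\rho^{-6}\lambda^{-1/8}$. Therefore

$$
\|m(VF^\perp)-V_\ell(\phi+\phi^-)\|_{L^1L^2}\le C_\delta\rho^{-6}\lambda^{-1/8},\qquad\phi^-:=mF^-=\overline{\phi_{\lambda,-\omega}} .
$$

Next, $M=\Pi_+\tilde P_\lambda m$, and (2.2) gives $\|\Pi_+\tilde P_\lambda(\eta_a\phi)-\eta_a\phi\|\le C(\rho\lambda)^{-1}$. Sobolev's inequality gives $\|V_\ell\|_{L^2L^\infty}\le C_\delta\lambda^{1/2}$. We arrive at

$$
\langle M(VF^\perp),\eta_a\phi\rangle\simeq\langle V_\ell\phi,\eta_a\phi\rangle+\langle V_\ell\phi^-,\eta_a\phi\rangle .
$$

We have $|V_\ell|\le\sigma(1+G_\ell*|u|)$, and $V_\ell$ vanishes on $\mathcal B_a(t)$ when $r(\gamma_a(t))<\delta/2$. The first term is thus bounded by $\sigma(1+\alpha_a)e_a$.

*Step 4: Waves in the opposite direction.* In the second term we split $V_\ell=V_\rho+(V_\ell-V_\rho)$.

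By (3.2) and (3.3), the matrix $W=\eta_aV_\rho$ satisfies

$$
\|W\|_{L^\infty W^{1,\infty}}+\|\partial_tW\|_{L^1L^\infty}\le C_\delta\rho^{-4}.
$$

Put $\psi=|D|^{-1}\phi^-$, so that $\|\psi\|\le C/\lambda$. Using (2.1), and then (2.2) for $|D|\tilde P_\lambda$, we find

$$
0\simeq\frac d{dt}\langle W\psi,\phi\rangle\simeq i\langle W\phi^-,\phi\rangle+i\langle W\psi,|D|\phi\rangle\simeq2i\langle W\phi^-,\phi\rangle .
$$

Hence the contribution of $V_\rho$ is negligible.

Integrating (3.8) over $\ell\le s\le\rho$ gives, on $\mathcal B_a(t)$,

$$
|V_\ell-V_\rho|\le\beta_a(t):=C_\delta\,N_{2\rho}(\gamma_a(t))\log\lambda .
$$

The remaining term is therefore at most $b_ae_a^{1/2}$, where $b_a^2=\beta_a^2\int\eta_a|\phi_{\lambda,-\omega}|^2$.

For any beam $a'=(\lambda,-\omega,y')$, write $a\sim a'$ if $\mathcal B_a(t)$ and $\mathcal B_{a'}(t)$ meet for some $t$. They move in opposite directions, so they meet during a time of at most $2\rho$. By the Cauchy–Schwarz inequality,

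$$
\|b_a\|_{L^1(0,T)}^2\le2\rho\,\|\beta_a\|_{L^2(0,T)}^2\sum_{a':\,a\sim a'}e_{a'}^* .\tag{3.9}
$$

Fix $a'$, $t$, and $z\in\operatorname{supp}\zeta$. The points $\gamma_a(t)$ with $a\sim a'$ are $\rho$-separated and lie within $2\rho$ of the line $y'+\mathbb R\omega$. The part of this line on which $|\underline x-\underline z|\le5\rho$ has length at most $C\rho^{1/2}$. If $|\omega_3|\ge\frac12$, this follows from the third coordinate. Otherwise it follows because $r^2$ is quadratic along the line, with leading coefficient at least $\frac34$.

Consequently, at most $C\rho^{-1/2}$ of these beams satisfy $|\underline\gamma_a(t)-\underline z|\le2\rho$. Integrating in $z$ gives

$$
\sum_{a:\,a\sim a'}\beta_a(t)^2\le C_\delta\rho^{-1/2}\|g(t)\|^2\log^2\lambda .
$$

With (3.9) and (3.6), the sum over the relevant beams of frequency $\lambda$ satisfies

$$
\sum_a\|b_a\|_{L^1(0,T)}^2\le C_\delta\rho^{1/2}\log^2\lambda\le C_\delta\lambda^{-1/800}.\tag{3.10}
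$$

*Step 5: Gronwall's inequality.* We have shown that

$$
e_a(t)\le e_a(0)+R_a+2\sigma\int_0^t(1+\alpha_a)e_a\,ds+2\|s_a+b_a\|_{L^1}(e_a^*)^{1/2},
$$

where the numbers $R_a\ge0$ of frequency $\lambda$ sum to at most $C_\delta\rho$. For a good beam, the inequalities of Gronwall and Young yield

$$
e_a^*\le Ce^{C\kappa}\big(e_a(0)+R_a+\|s_a\|_{L^1}^2+\|b_a\|_{L^1}^2\big).
$$

Summing with (2.5), (3.7), and (3.10) proves the proposition. ∎

### 3.4 Capacity of strongly amplified beams

**Proposition 3.4.** *There is a cutoff $\chi$ such that $\chi(t,\cdot)=1$ on $\Omega\cap\mathcal B_a(t)$ for every bad beam $a$ and every $t$, and*

$$
[\chi]\le C\big(\log\tfrac1\delta\big)^{-1/4},\qquad\|\chi\|_{L^\infty C^2}\le Cn^{1/50}.
$$

*Proof.* If no beam is bad, take $\chi=0$. For bad beams $a,a'$, put

$$
D_{aa'}=|\underline\gamma_a-\underline\gamma_{a'}|,\qquad h_{aa'}=\rho_a+\rho_{a'},\qquad k_{aa'}=\log\frac{10R}{\max_tD_{aa'}+h_{aa'}}\ge1 .
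$$

Let $\pi$ minimize $\sum k_{aa'}\pi_a\pi_{a'}$ among probability vectors on the finite set of bad beams. Denote the minimum by $\Lambda\ge1$. Varying $\pi$ towards a vertex of the simplex gives

$$
\sum_{a'}k_{aa'}\pi_{a'}\ge\Lambda\qquad\text{for every bad }a.\tag{3.11}
$$

*Step 1: A lower bound for $\Lambda$.* Fix $t$ and consider the bad beams with $r_a:=r(\gamma_a(t))\ge\delta/2$. Let $x_a\in\mathcal B_a(t)$ attain the maximum in the definition of $\alpha_a(t)$. Let $\mu_a$ be the convolution of $G_{\ell_a}$ with the uniform probability measure on the rotation orbit of $x_a$. By symmetry, $\alpha_a(t)=\int|u|\,d\mu_a$. The duality of $\dot H^1$ and $\dot H^{-1}$ gives

$$
\sum_a\pi_a\alpha_a(t)\le\|\nabla u(t)\|\Big(\sum_{a,a'}\pi_a\pi_{a'}I_{aa'}\Big)^{1/2},\qquad I_{aa'}=\iint\frac{d\mu_a(x)\,d\mu_{a'}(x')}{4\pi|x-x'|}.
$$

If the azimuthal angles of $x$ and $x'$ differ by $\vartheta\in[0,\pi]$, then $|x-x'|\ge c(|\underline x-\underline x'|+r(x)\vartheta)$. Also, $G_\ell*G_{\ell'}*|\cdot|^{-1}\le C(|\cdot|+\ell+\ell')^{-1}$, and $r(x_a)$ is comparable to $r_a$. Integration in $\vartheta$ yields

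$$
I_{aa'}\le\frac C{r_a}\log\Big(2+\frac{r_a}{|\underline x_a-\underline x_{a'}|+\ell_a+\ell_{a'}}\Big)\le\frac C{r_a}\log\Big(2+\frac{r_a}{D_{aa'}+h_{aa'}}\Big).
$$

We check the second inequality, omitting the indices on $D$ and $h$. If $D\ge2h$, then $|\underline x_a-\underline x_{a'}|\ge(D+h)/3$. If $D<2h$, the first logarithm is at most $C\log\frac1h$, because $\ell=\rho^{175}$. The second is at least $c\log\frac1h$, because $r_a\ge\delta/2\ge c\sqrt h$.

Split time into the sets $\{s/2<r_a\le s\}$, where $s=2^{-l}R\ge\delta/2$. There are at most $C\log\frac1\delta$ of them. By Lemma 2.8, the last bound for $I_{aa'}$ has integral at most $Ck_{aa'}$ on each. Since all beams considered are bad,

$$
\kappa\le\sum_a\pi_a\int_0^T\alpha_a\,dt\le C\big(\Lambda\log\tfrac1\delta\big)^{1/2}.
$$

By the choice of $\kappa$, this means

$$
\Lambda\ge c\big(\log\tfrac1\delta\big)^{1/2}.\tag{3.12}
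$$

*Step 2: The cutoff.* For $z\in\underline\Omega$, define the nonnegative functions

$$
U_a(t,z)=\log\frac{10R}{(|z-\underline\gamma_a(t)|^2+\rho_a^2)^{1/2}},\qquad\Phi=\frac1\Lambda\sum_a\pi_aU_a .
$$

Let $\chi=f(\Phi)$, where $f:[0,\infty)\to[0,1]$ is a fixed smooth function with $f(0)=0$ and $f=1$ on $[1,\infty)$. For $x\in\Omega\cap\mathcal B_a(t)$ we have $U_{a'}(t,\underline x)\ge k_{aa'}$. By (3.11), $\chi=1$ at such points.

We have $\|U_a(t)\|_{L^1(\underline\Omega)}\le C$ and $\|\Delta_zU_a(t)\|_{L^1}\le2\pi$. Furthermore,

$$
|\nabla_{t,z}\Phi|\le\frac C\Lambda H,\qquad H=\sum_a\frac{\pi_a}{|z-\underline\gamma_a|+\rho_a}.
$$

Expand $H^2$ and split each integral at $|z-\underline\gamma_a|=2(D_{aa'}+h_{aa'})$. The inner region contributes a constant and the outer region a logarithm, so

$$
\|H(t)\|_{L^2(\underline\Omega)}^2\le C\sum_{a,a'}\pi_a\pi_{a'}\log\Big(2+\frac R{D_{aa'}(t)+h_{aa'}}\Big).
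$$

By Minkowski's inequality and Lemma 2.8 with $s=R$ and $m=2$, the right-hand side has norm at most $C\Lambda$ in $L^2(0,T)$. Since $\Delta\chi=f'\Delta\Phi+f''|\nabla\Phi|^2$, we obtain $[\chi]\le C\Lambda^{-1/2}$. The first estimate now follows from (3.12). The second follows from $\rho_a^{-2}\le(2n^2)^{1/100}$. ∎

We now restore the index $n$ and combine the two propositions.

**Proposition 3.5.** *For every $\varepsilon>0$ there are cutoffs $\chi_n$ with $[\chi_n]\le\varepsilon$ and $\|\chi_n\|_{L^\infty C^2}\le Cn^{1/50}$ such that*

$$
\limsup_n\|(1-\chi_n)(B_n-B)\|_{L^2((0,T)\times\Omega)}\le\varepsilon .
$$

*Proof.* Take $\chi_n$ from Proposition 3.4, with $\delta$ and $\lambda_0$ to be chosen. Put $P_\ge=\sum_{\lambda\ge\lambda_0}P_\lambda^2$ and decompose

$$
B_n-B=(I-P_\ge)(B_n-B)+\sum_{\lambda>2n^2}P_\lambda^2B_n-P_\ge B+\sum_{\lambda_0\le\lambda\le2n^2}P_\lambda^2B_n .
$$

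The first term tends to zero boundedly and pointwise. The second tends to zero in $L^\infty L^2$ by (3.3). By (2.1) and (2.5), the last term is the magnetic component of $2\operatorname{Re}Z$, where

$$
Z=\sum_{\lambda_0\le\lambda\le2n^2}\sum_\omega M_{\lambda\omega}\phi_{\lambda\omega}.
$$

Let $\eta_{\lambda\omega}$ be the sum of the $\eta_a$ over the good beams of frequency $\lambda$ and direction $\omega$. At a point of $\Omega$ with $\chi_n<1$, only good beams are present, so $\eta_{\lambda\omega}=1$. At such points,

$$
Z=\sum_{\lambda,\omega}M_{\lambda\omega}(\eta_{\lambda\omega}\phi_{\lambda\omega})-\sum_{\lambda,\omega}[M_{\lambda\omega},\eta_{\lambda\omega}]\phi_{\lambda\omega}.
$$

By the dual form of (2.5), the first sum has squared $L^2$-norm at most $\sum_{a\ \rm good}e_a^*$. By (2.2), the second has norm at most $C\sum_{\lambda\ge\lambda_0}\rho^{-11}\lambda^{-1}\le C\lambda_0^{-1/2}$.

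Proposition 3.3 now bounds the upper limit in the statement by $Ce^{C\kappa}\delta^{1/2}$ plus terms that vanish as $\lambda_0\to\infty$ for fixed $\delta$. Since $\kappa=(\log\frac1\delta)^{3/4}$, we have $e^{C\kappa}\delta^{1/2}\to0$ as $\delta\to0$. We first choose $\delta$ small and then $\lambda_0$ large. ∎

### 3.5 Convergence to the energy-variational and weak formulations

Let $\varphi\in\mathcal D_T$, and let $\chi_n$ be measurable functions with values in $[0,1]$. Young's inequality gives

$$
(1-\chi_n)X_n\cdot\varphi\le\frac1\sigma|j_n-j|^2+\frac\sigma4(1-\chi_n)^2|\varphi|^2|B_n-B|^2 .
$$

Together with (3.4), this yields a localized energy-variational inequality:

$$
\mathcal G(T)+\mathcal L(\varphi)\le\frac\sigma4\limsup_n\iint(1-\chi_n)^2|\varphi|^2|B_n-B|^2+\limsup_n\Big|\iint X_n\cdot\chi_n\varphi\Big| .\tag{3.13}
$$

*Proof of Proposition 2.4.* Take $\chi_n=0$. Weak convergence gives $\limsup_n\|B_n(t)-B(t)\|^2\le2(\mathcal E^*-\mathcal E)(t)$ for every $t$. By Fatou's lemma, (3.13) implies (2.3) with the stated weight. No symmetry has been used. ∎

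*Proof of Theorem 2.3.* Let $\varphi\in\mathcal D_T$ be axisymmetric and vanish near the axis. Choose $\Omega$ containing its spatial support in the interior. For $0<\varepsilon\le1$, take $\chi_n$ from Proposition 3.5. The first term on the right of (3.13) is then at most $C\varepsilon^2$.

For the second term, let $w_n$ be the field that Lemma 2.7 associates with $\chi_n$. Put $Y_n=j_n\times B_n-(u_n\cdot\nabla)u_n$, which is bounded in $L^2L^1$. Testing (3.1) with $w_n$ gives

$$
\Big|\iint Y_n\cdot S_nw_n\Big|=\Big|\iint-u_n\cdot\partial_tw_n+\nu\nabla u_n:\nabla w_n\Big|\le C\varepsilon^{1/2}.
$$

We have $\|w_n-\chi_n\varphi\|_{L^2L^\infty}\le C\varepsilon^{1/2}$ and

$$
\|S_nw_n-w_n\|_{L^\infty L^\infty}\le Cn^{-1/2}\|w_n\|_{L^\infty H^2}\le Cn^{1/50-1/2}\to0 .
$$

Moreover, $(u_n\cdot\nabla)u_n$ is bounded in $L^1L^{3/2}$, and $\|\chi_n\varphi\|_{L^\infty L^3}\le C\varepsilon^{1/3}$. It follows that

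$$
\limsup_n\Big|\iint(j_n\times B_n)\cdot\chi_n\varphi\Big|\le C\varepsilon^{1/3}.
$$

The rest of $X_n$ is $-j_n\times B-j\times(B_n-B)$. Its contribution is bounded by

$$
C\big\|\chi_n(|B|+|j|)\big\|_{L^2((0,T)\times\Omega)}.
$$

The function $|B|+|j|$ is fixed and square integrable, while $0\le\chi_n\le1$ and $\|\chi_n\|_{L^\infty L^1}\le\varepsilon$. This bound therefore tends to zero as $\varepsilon\to0$, uniformly in $n$.

Letting $\varepsilon\to0$ in (3.13) gives $\mathcal G(T)+\mathcal L(\varphi)\le0$. By Lemma 2.5, the limit $(u,E,B)$ is a Leray solution. ∎
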